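\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\fpr}{\mathrm{fpr}}
\newcommand{\PSL}{\mathrm{PSL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Abhyankar's Conjecture for Profinite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Our goal is to determine the Galois groups of the infinite \'etale covers of a smooth affine curve $U$ over an algebraically closed field of characteristic $p>0$. The finite Galois groups are given by Abhyankar's conjecture, proved by Raynaud and Harbater. Let $U$ have genus $g$ and $n$ punctures. We prove that a countably based profinite group is a quotient of $\pi_1(U)$ if and only if its maximal prime-to-$p$ quotient is generated by $2g+n-1$ elements and each of its open subgroups has finitely generated maximal prime-to-$p$ quotient. Over $\Fbar_p$ this lists all quotients of $\pi_1(U)$.

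As applications, $\pi_1(U)$ surjects onto the fundamental group of a curve of the same type in characteristic zero, and two affine curves over $\Fbar_p$ with the same Euler characteristic have fundamental groups that are retracts of each other. In particular the analogue of Tamagawa's conjecture for surjective homomorphisms is false.

The tools are a Grothendieck--Ogg--Shafarevich formula with nonabelian coefficients and a power-saving bound for fixed point ratios in primitive permutation groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
No description is known of the \'etale fundamental group of an affine curve in characteristic $p$ as a profinite group. Its finite quotients are known. The aim of this paper is to find the infinite ones.

We recall earlier work in Section~\ref{sec:earlier} and state our theorem in Section~\ref{sec:statement}. The two tools of the proof are described in Section~\ref{sec:method}.

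\subsection{Fundamental groups of affine curves}\label{sec:earlier}
Kondo and Yasuda \cite{KY} attach a locally profinite group to the affine line over $\Fbar_p$. The fundamental group of every smooth affine curve over $\Fbar_p$ is a compact open subgroup of it. They restate a conjecture of Tamagawa \cite[Conjecture 1.13]{Ta2} as follows: every isomorphism between two compact open subgroups is a conjugation. Thus $\pi_1(U)$ is expected to remember the curve $U$. We do not address that conjecture here. We ask instead what the quotients of $\pi_1(U)$ are, and how much they remember.

For finite quotients the answer was conjectured by Abhyankar \cite{Ab} and proved by Raynaud \cite{Ra2} and Harbater \cite{Ha}; see \cite{HOPS} for a survey. Pop \cite{Po1} then solved all finite embedding problems whose kernel is generated by $p$-subgroups. Later work on $\pi_1(U)$ as an infinite group concerns mostly its subgroups \cite{Ku,HS,BK}.

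Since $\pi_1(U)$ is not finitely generated, the infinite quotients cannot be read off from the finite ones. For example, let $\ell\equiv1 \bmod p$ be a prime and let $\Z/p$ act on $\F_\ell$ by a faithful character. Every finite quotient of $\F_\ell^{\mathbb N}\rtimes\Z/p$ is a Galois group over $\A^1$, but the group itself is not, because a curve has only finitely many \'etale $\Z/\ell$-covers. Some infinite groups are easily realized. One can iterate Pop's theorem if the group has arbitrarily small open normal subgroups generated by pro-$p$ subgroups, and one can use the projectivity of $\pi_1(U)$ if the Frattini subgroup is open. Neither argument applies to a free profinite group of rank $2$.

\subsection{Our theorem on profinite quotients}\label{sec:statement}

\subsubsection{}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a smooth connected projective curve of genus $g$ over $k$, and let $\Sigma\subset X(k)$ be a set of $n\ge1$ points. We put
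\[
U=X\setminus\Sigma,\qquad \Pi=\pi_1(U),\qquad r=r(U)=2g+n-1 .
\]

\subsubsection{}
Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological. For a profinite group $G$, let $p(G)$ be the subgroup generated by all pro-$p$ subgroups. Then $G^{(p')}=G/p(G)$ is the maximal pro-$p'$ quotient. We call $G$ \emph{quasi-$p$} if $G=p(G)$, and \emph{countably based} if it has at most countably many open subgroups.

\begin{thm}\label{thm:main}
A countably based profinite group $G$ is a quotient of $\pi_1(U)$ if and only if the following two conditions hold.
\begin{enumerate}
\item The group $G^{(p')}$ is generated by $2g+n-1$ elements.
\item For every open subgroup $H\subset G$, the group $H^{(p')}$ is finitely generated.
\end{enumerate}
\end{thm}

\subsubsection{}
If $k$ is countable, for instance $k=\Fbar_p$, then $\Pi$ is countably based, and the theorem lists all of its quotients. We prove a sharper statement about embedding problems (Theorem~\ref{thm:lifting}), whose case of a finite group is Pop's theorem. The following consequences are proved in Section~\ref{sec:applications}.
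\begin{itemize}
\item Abhyankar's criterion holds verbatim for finitely generated profinite groups. In particular, the fundamental group of a complex curve of type $(g,n)$ is a retract of $\pi_1(U)$.
\item For affine curves $U$, $V$ over $\Fbar_p$, there is an epimorphism $\pi_1(U)\to\pi_1(V)$ if and only if $r(U)\ge r(V)$. So the quotients of $\pi_1(U)$ remember exactly one integer.
\item Over $\Fbar_p$, the group $\pi_1(\A^1)$ surjects onto $\pi_1(\A^m)$ for every $m$.
\end{itemize}
The theorem is false for groups that are not countably based, however large $k$ is (Proposition~\ref{prop:uncountable}).

\subsection{Torsors and fixed points}\label{sec:method}
The difficulty is the following. Suppose that $G$ has an open normal pro-$p'$ subgroup $N$. Once the finite cover with group $G/N$ is chosen, all wild ramification is fixed. So one finite cover must allow infinitely many further embedding problems to be solved. We show that any cover with sufficiently deep wild ramification does.

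The first tool is an exact count of the lifts of a homomorphism through a finite kernel of order prime to $p$ (Theorem~\ref{thm:GOS}). For an abelian kernel this is the Grothendieck--Ogg--Shafarevich formula, whose use in embedding problems is due to Serre \cite{Se}; see also \cite{BE}. For a simple kernel we lift the cover to characteristic zero by the theorem of Obus--Wewers and Pop (the Oort conjecture).

The count expresses the proportion of lifts that fall into a maximal subgroup through the fixed point ratios of the ramification groups. The second tool bounds these ratios by a negative power of the index (Theorem~\ref{thm:fpr}). For related bounds on the fixed point ratios of $p$-elements, see \cite{GMMMR}. We then sum over all maximal subgroups. Counting lifts to find a surjective one goes back to Gasch\"utz \cite{Ga}, and summing over maximal subgroups is the usual method of probabilistic generation \cite{MS}. Both tools depend on the classification of finite simple groups.

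\subsection{Organization}
Section~\ref{sec:coprime} collects generalities on coprime actions. Sections~\ref{sec:GOS} and~\ref{sec:fpr} prove the two tools and are independent of each other. The main theorem is proved in Section~\ref{sec:lifting} and applied in Section~\ref{sec:applications}. Section~\ref{sec:uncountable} contains the counterexample with an uncountable base.

\section{Generalities on coprime actions}\label{sec:coprime}
In this section we introduce a numerical invariant of a coprime action. It will measure both conductors and fixed point ratios.

\subsection{The invariant $\delta$}
Let a finite $p$-group $P$ act on a finite group $K$ of order prime to $p$. We use the following standard facts \cite[Chapters 3 and 4]{Is}.
\begin{itemize}
\item[(C1)] The set $H^1(P,K)$ is trivial. If $R\subset K$ is a $P$-stable subgroup, then every $P$-fixed coset in $K/R$ meets $C_K(P)$.
\item[(C2)] For a prime $\ell$, every $P$-stable $\ell$-subgroup lies in a $P$-stable Sylow $\ell$-subgroup. If $K_\ell$ is a $P$-stable Sylow $\ell$-subgroup, then $C_{K_\ell}(P)$ is a Sylow $\ell$-subgroup of $C_K(P)$.
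\item[(C3)] We have $K=[K,P]\,C_K(P)$ and $[[K,P],P]=[K,P]$.
\end{itemize}
We put
\[
\delta_P(K)=\log|K:C_K(P)| ,
\]
and omit $P$ when it is clear. The same notation is used for a pro-$p$ group acting through a finite quotient. For an element or a group acting on a finite set $\Omega$, we write $\fpr(-,\Omega)$ for the proportion of fixed points.

\begin{lem}\label{lem:delta}
Let $R\subset K$ be a $P$-stable subgroup.
\begin{enumerate}
\item If $R$ is normal, then $\delta(K)=\delta(R)+\delta(K/R)$.
\item If $K_\ell$ is a $P$-stable Sylow $\ell$-subgroup for each $\ell$, then $\delta(K)=\sum_\ell\delta(K_\ell)$.
\item We have $-\log\fpr(P,K/R)=\delta(K)-\delta(R)$. If $P$ acts nontrivially on $K/R$, then $\fpr(P,K/R)\le1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
By (C1) the number of fixed cosets is $|C_K(P):C_R(P)|$. This gives (1) and the formula in (3). Statement (2) follows from (C2).

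Choose $P$-stable Sylow subgroups $R_\ell\subset K_\ell$ of $R$ and $K$. By the formula in (3), $\delta(K_\ell)-\delta(R_\ell)$ is a nonnegative integer multiple of $\log\ell$. By (2), $\fpr(P,K/R)$ is therefore the reciprocal of an integer. This proves the last assertion.
\end{proof}

\subsection{Simple groups of order prime to $p$}\label{sec:simple}
Let $T$ be a nonabelian finite simple group of order prime to $p$. Then $p$ is odd, by the odd order theorem. We use the following consequences of the classification.
\begin{itemize}
\item[(S1)] The group $T$ is generated by two elements. The group $\Aut(T)$ has a normal $p$-complement and cyclic Sylow $p$-subgroups. If $p$ divides $|\Aut(T)|$, then $T$ is of Lie type and the elements of order $p$ are conjugate to field automorphisms. (See \cite[Theorem 2.5.12]{GLS} for the automorphisms.)
\item[(S2)] Let $T$ be of Lie type over $\F_q$, other than $\PSL_2(q)$ and finitely many exceptions. In a faithful transitive action of an almost simple group with socle $T$, every nontrivial element has fixed point ratio at most $4/(3q)$ \cite[Theorem 1]{LS}; see also \cite{Bu}.
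\item[(S3)] Let $T$ be of Lie type and let $y\in\Aut(T)$ have prime order. The number of $T$-conjugates of $y$ needed to generate $\langle T,y\rangle$ is bounded in terms of the Lie rank of $T$ \cite{GS}.
\end{itemize}

\begin{lem}\label{lem:simple}
There are constants $0<c_0\le1/2$ and $\alpha$, depending only on $p$, with the following properties. Let $T$ be as above and let $y\in\Aut(T)$ have order $p$.
\begin{enumerate}
\item For every proper $y$-stable subgroup $R\subset T$, we have $\delta(T)-\delta(R)\ge c_0\log|T|$, where $\delta=\delta_{\langle y\rangle}$.
\item The group $T\langle y\rangle$ is generated by $\alpha$ conjugates of $y$ under $T$.
\end{enumerate}
\end{lem}
\begin{proof}
By (S1), $T$ is of Lie type over some $\F_q$. The Weyl group of $T$ is a section of $T$, and it contains an element of order $p$ if the rank is large. Hence the rank is bounded in terms of $p$. So (2) follows from (S3), and $|T|\le q^C$ with $C$ depending only on $p$.

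The group $T\langle y\rangle$ acts faithfully on $T/R$. In particular $\delta(T)>\delta(R)$, so we may discard finitely many groups $T$ in proving (1). If $T\ne\PSL_2(q)$, then (S2) gives $\fpr(y,T/R)\le4/(3q)\le q^{-1/2}$. If $T=\PSL_2(q)$, then $p\ge5$ and $C_T(y)\cong\PSL_2(q^{1/p})$ has order at most $q^{3/5}$. As $q\ge32$, we have $|T:R|>q$, so $\fpr(y,T/R)\le q^{-2/5}$. Now (1) follows from Lemma~\ref{lem:delta}(3).
\end{proof}

\section{Counting torsors}\label{sec:GOS}
The aim of this section is to extend the Grothendieck--Ogg--Shafarevich formula to nonabelian coefficients of order prime to $p$.

\subsection{Preliminaries on $\Pi$}
For $x\in\Sigma$ we choose an inertia group $I_x\subset\Pi$. Let $I_x^u$, $u>0$, be its ramification groups in the upper numbering. They are pro-$p$ groups. We use the following results.
\begin{itemize}
\item[(F1)] The group $\Pi$ is projective: a homomorphism from $\Pi$ lifts through every epimorphism of profinite groups \cite[Proposition 1]{Se}.
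\item[(F2)] The group $\Pi^{(p')}$ is a free pro-$p'$ group of rank $r$. More generally, for the complement of disjoint sections in a smooth projective curve over a complete discrete valuation ring with residue field $k$, the geometric generic fiber and the special fiber have the same torsors under a finite group of order prime to $p$ \cite[XIII]{SGA1}.
\item[(F3)] For a finite $\F_\ell[\Pi]$-module $M$ with $\ell\ne p$, we have \cite{Ra1}
\[
\dim H^1(\Pi,M)-\dim H^0(\Pi,M)=(r-1)\dim M+\sum_{x\in\Sigma}\int_0^\infty\dim (M/M^{I_x^u})\,du .
\]
\item[(F4)] Let a finite group act faithfully on a smooth connected projective curve over $k$, with cyclic stabilizers. Then the curve and the action lift to a smooth projective curve over a complete discrete valuation ring of characteristic zero with residue field $k$ \cite{OW,Po2}.
\end{itemize}

\subsection{The formula}
A \emph{$\Pi$-group} is a finite group $K$ of order prime to $p$ with a continuous action of $\Pi$. Let $Z^1(\Pi,K)$ be the set of continuous $1$-cocycles. We define
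\[
\Sw(K)=\sum_{x\in\Sigma}\int_0^\infty\delta_{I_x^u}(K)\,du .
\]

\begin{thm}\label{thm:GOS}
For every $\Pi$-group $K$ we have $|Z^1(\Pi,K)|=|K|^{r}e^{\Sw(K)}$.
\end{thm}

Put
\[
z(K)=|Z^1(\Pi,K)|/|K|,\qquad w(K)=|K|^{r-1}e^{\Sw(K)} .
\]
Then $z(K)$ counts the torsors on $U$ under the group scheme defined by $K$, each with weight $1/|\Aut|$. We have to show that $z(K)=w(K)$. We need three lemmas.

\subsubsection{}
Let $K'\subset K$ be a $\Pi$-stable normal subgroup and let $\xi\in Z^1(\Pi,K)$. We write ${}_\xi K'$ for $K'$ with the twisted action $\gamma*a=\xi(\gamma)\gamma(a)\xi(\gamma)^{-1}$.

\begin{lem}\label{lem:devissage}
\begin{enumerate}
\item We have $z({}_\xi K)=z(K)$ and $w({}_\xi K')=w(K')$.
\item If $z=w$ holds for $K/K'$ and for all the ${}_\xi K'$, then it holds for $K$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiplication by $\xi$ is a bijection $Z^1(\Pi,{}_\xi K)\to Z^1(\Pi,K)$. On the wild inertia group at $x$, the cocycle $\xi$ is a coboundary by (C1), say $\xi(\gamma)=b^{-1}\gamma(b)$. Then conjugation by $b$ is an isomorphism ${}_\xi K'\to K'$ compatible with wild inertia. This proves (1).

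The map $Z^1(\Pi,K)\to Z^1(\Pi,K/K')$ is surjective by (F1). Its fiber through $\xi$ is in bijection with $Z^1(\Pi,{}_\xi K')$. Under the hypothesis of (2), every fiber has $|K'|\,w(K')$ elements by (1). Hence $z(K)=w(K')w(K/K')$, which equals $w(K)$ by Lemma~\ref{lem:delta}(1).
\end{proof}

\begin{lem}\label{lem:solvable}
If $K$ is solvable, then $z(K)=w(K)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:devissage} and induction on $|K|$, we may assume that $K$ is an elementary abelian $\ell$-group. Then $z(K)=|H^1(\Pi,K)|/|H^0(\Pi,K)|$, and the claim is (F3).
\end{proof}

\begin{lem}\label{lem:GOSsimple}
If $K=T$ is a nonabelian simple group, then $z(T)=w(T)$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the image of $\Pi$ in $\Aut(T)$. Let $V\to U$ be the corresponding $\Lambda$-cover and $Y$ the smooth completion of $V$. Then $z(T)$ is the weighted number of $\Lambda$-equivariant $T$-torsors on $V$.

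The stabilizer of a point of $Y$ has the form $P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. By (S1), $P$ is cyclic, and $[P,C]$ lies both in $P$ and in the normal $p$-complement of $\Aut(T)$. So $[P,C]=1$ and the stabilizer is cyclic. By (F4), $Y$ lifts with its action to a smooth projective curve $\mathcal Y$ over a ring $\mathcal O$ of characteristic zero.

For each $x\in\Sigma$ choose $y\in Y$ above $x$, and let $I$ be its stabilizer. It acts on the completed local ring $\mathcal O[[t]]$ of $\mathcal Y$ at $y$. For $1\ne\sigma\in I$, let $i(\sigma)\ge1$ be the order of vanishing of the reduction of $\sigma(t)-t$. By Weierstrass preparation, $\sigma$ has exactly $i(\sigma)$ fixed points in the geometric open disc at $y$. Here we use that the fixed points of a nontrivial automorphism of finite order are simple in characteristic zero.

Since $I$ is cyclic, after enlarging $\mathcal O$ there is an $I$-fixed section through $y$. We call it the marked section. The $\Lambda$-translates of the marked sections are disjoint and lift $Y\setminus V$. Let $V_0$ be the geometric generic fiber of their complement in $\mathcal Y$. By (F2), $z(T)$ is the weighted number of $\Lambda$-equivariant $T$-torsors on $V_0$.

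The quotient $[V_0/\Lambda]$ is an orbifold curve of genus $g$ with $n$ punctures in characteristic zero. Let $P_1,\dots,P_h$ be the stabilizers at its orbifold points. As $n\ge1$, its fundamental group is the profinite completion of the free product $F_r*P_1*\dots*P_h$, where $F_r$ is free of rank $r$. The orbifold points all come from the discs above, since $\Lambda$ acts freely on $V$. An element $\sigma\in I$ whose order is not a power of $p$ has $i(\sigma)=1$, so it fixes only the marked point of the disc. Hence the $P_j$ are $p$-groups. By (C1) we obtain
\begin{equation}\label{eq:orbifold}
|T|\,z(T)=|T|^r\prod_{j}|Z^1(P_j,T)|=|T|^r\prod_j|T:C_T(P_j)| .
\end{equation}

It remains to count the orbifold points above $x$. Let $I_s$, $s>0$, be the ramification groups of $I$ in the lower numbering. Let $P=\langle\sigma\rangle$ be a nontrivial $p$-subgroup of $I$. The number of unmarked points of the disc fixed by $P$ is $i(\sigma)-1$, which is the length of $\{s>0:I_s\supset P\}$. The $p$-subgroups of $I$ are totally ordered. So the number of unmarked points with stabilizer exactly $P$ is the length of $\{s>0:I_s=P\}$. These points form $I$-orbits of size $|I:P|$, and the upper numbering is defined by $du=ds/|I:I_s|$. Thus the number of orbits is the length of $\{u>0:I^u=P\}$. Therefore the last product in \eqref{eq:orbifold} equals $e^{\Sw(T)}$.
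\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GOS}]
By Lemma~\ref{lem:devissage} and induction on $|K|$, we may assume that $K$ has no proper nontrivial $\Pi$-stable normal subgroup. By Lemma~\ref{lem:solvable}, we may assume that $K$ is a product of nonabelian simple groups permuted transitively by $\Pi$. Let $T$ be one factor. Its stabilizer is $\Pi'=\pi_1(U')$ for a finite \'etale cover $U'\to U$, and $K$ is the coinduced group $\mathrm{Coind}_{\Pi'}^{\Pi}T$. Write $z'$, $w'$ for the invariants formed on $U'$. By Shapiro's lemma, $z(\mathrm{Coind}\,R)=z'(R)$ for every $\Pi'$-group $R$. By Lemma~\ref{lem:GOSsimple} for $U'$, it suffices to show that $w(K)=w'(T)$.

Let $T_\ell$ be a Sylow $\ell$-subgroup of $T$. By the Frattini argument its normalizer in $T\rtimes\Pi'$ surjects onto $\Pi'$. By (F1) this surjection has a section. This means that $T_\ell$ is $\Pi'$-stable in some twist of $T$. The coinduction of this twist is a twist of $K$, and $K_\ell=\mathrm{Coind}\,T_\ell$ is a $\Pi$-stable Sylow $\ell$-subgroup of it. Lemmas~\ref{lem:delta}(2), \ref{lem:devissage}(1) and~\ref{lem:solvable} now give
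\[
w(K)=\prod_\ell w(K_\ell)=\prod_\ell z(K_\ell)=\prod_\ell z'(T_\ell)=\prod_\ell w'(T_\ell)=w'(T). \qedhere
\]
\end{proof}

\begin{cor}\label{cor:conductor}
Let $\Lambda$ be a finite group, $\ell\ne p$ a prime, and $M\neq0$ a finite $\F_\ell[\Lambda]$-module. Let $\Pi\to M^m\rtimes\Lambda$ be an epimorphism. Suppose that $B>0$ and that $I_x^B$ has trivial image in $\Lambda$ for all $x\in\Sigma$. Then $m\le(r+nB)\dim M$.
\end{cor}
\begin{proof}
The epimorphism gives a cocycle $\Pi\to M^m$ which is surjective as a map. Its $m$ components are therefore linearly independent in $Z^1(\Pi,M)$. Since $\Sw(M)\le nB\log|M|$, we get $\ell^m\le|M|^{r+nB}$.
\end{proof}

\section{Fixed point ratios}\label{sec:fpr}
This section is purely group theoretic. Its aim is the following bound.

\begin{thm}\label{thm:fpr}
For each $s\ge1$ there is a constant $c=c(p,s)>0$ with the following property. Let $\Gamma$ be a primitive permutation group on a finite set $\Omega$. Suppose that $\Gamma$ has a normal subgroup $N\ne1$ of order prime to $p$ and of index at most $s$. Then $\fpr(y,\Omega)\le|\Omega|^{-c}$ for every $y\in\Gamma$ of order $p$.
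\end{thm}

\subsection{The linear case}
To prove Theorem~\ref{thm:fpr}, we need its analogue for modules. We use the familiar reduction of Hall--Higman type to a primitive linear group.

\begin{lem}\label{lem:linear}
There is a constant $c_1>0$, depending only on $p$, with the following property. Let $R=R_0\rtimes\langle y\rangle$ be a finite group, where $R_0$ has order prime to $p$ and $y$ has order $p$. Let $\ell\ne p$ be a prime and let $M$ be an irreducible module for $R$ over $\F_\ell$ or $\Fbar_\ell$, on which $y$ acts nontrivially. Then $\dim[M,y]\ge c_1\dim M$.
\end{lem}
\begin{proof}
We take $c_1=\min(1/4,1/\alpha)$, with $\alpha$ as in Lemma~\ref{lem:simple}. Since $y$ is semisimple, $\dim[M,y]$ is the codimension of the fixed space of $y$, and it is additive in exact sequences. An irreducible module over $\F_\ell$ becomes a sum of Galois conjugate irreducible modules over $\Fbar_\ell$, so we may work over $\Fbar_\ell$. We use induction on $|R|$, and may assume that $M$ is faithful.

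Put $L=[R_0,y]$, a normal subgroup of $R$. If $L=1$, then $y$ is a scalar different from $1$ and $[M,y]=M$. Suppose $L\ne1$. By Clifford's theorem, $L$ has no trivial composition factor on $M$. Since $L=[L,y]$, the element $y$ acts nontrivially on each composition factor of $M$ under $L\langle y\rangle$. If $L\ne R_0$, we conclude by induction. So we may assume that $R_0=[R_0,y]\ne1$. Then $R$ is generated by the conjugates of $y$.

Suppose that $M$ is a direct sum of at least two subspaces permuted transitively by $R$. Then $y$ moves some summand. If it also fixes one, then $R_0$ is transitive on the summands and Lemma~\ref{lem:delta}(3) applies. In either case $y$ moves at least half of the summands. Hence $\dim[M,y]\ge\frac12(1-\frac1p)\dim M\ge\frac14\dim M$.

We may thus assume that every normal subgroup of $R$ acts homogeneously. In particular, abelian normal subgroups act by scalars. It suffices to find at most $\max(3,\alpha)$ conjugates of $y$ which have no common nonzero fixed vector.

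Let $F^*$ be the generalized Fitting subgroup of $R_0$. If $y$ centralizes $F^*$, then so does $R$. As $C_{R_0}(F^*)\subset F^*$, the group $R_0$ is then central, a contradiction. Hence $y$ fails to centralize either $Q=O_q(R_0)$ for some prime $q$, or some component of $R_0$.

Consider the first case. If $Q$ had nilpotency class $j\ge3$, then the term $\gamma_{j-1}(Q)$ of its lower central series would be abelian, normal in $R$, and not central. So $[Q,Q]\subset Z(Q)$, and $Z(Q)$ consists of scalars. Put $W=[Q,y]\ne1$. By the three subgroups lemma, $W$ commutes with $C_Q(y)$. If $W$ were abelian, it would be central in $Q=WC_Q(y)$, and then $W=[W,y]=1$. So there are $a,b\in Q$ such that $[a,y]$ and $[b,y]$ do not commute. Their commutator is a nontrivial scalar in $\langle y,y^a,y^b\rangle$. This settles the first case.

Consider the second case, and let $\widetilde T$ be a component not centralized by $y$. Then $p$ is odd. The product $E$ of all components acts faithfully and homogeneously, and $\widetilde T$ is normal in $E$. So $\widetilde T$ fixes no nonzero vector. It suffices to show that $\widetilde T$ lies in a group generated by at most $\max(3,\alpha)$ conjugates of $y$.

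If $y$ normalizes $\widetilde T$, it induces an automorphism of order $p$ on $\widetilde T/Z(\widetilde T)$. The assertion then follows from Lemma~\ref{lem:simple}(2), since $\widetilde T$ is perfect. Otherwise $\widetilde T$, $\widetilde T^{y}$ and $\widetilde T^{y^{-1}}$ are three distinct components, which commute with each other. Let $a,b$ generate $\widetilde T$. The group $\langle y,y^a,y^b\rangle$ contains
\[
J_+=\langle a^{-1}a^{y},\,b^{-1}b^{y}\rangle\quad\text{and}\quad J_-=\langle a^{-1}a^{y^{-1}},\,b^{-1}b^{y^{-1}}\rangle ,
\]
and $[J_+,J_-]=[\widetilde T,\widetilde T]=\widetilde T$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fpr}}
We may assume that $y$ fixes a point of $\Omega$. Let $S$ be the stabilizer of this point. Let $K\subset N$ be a minimal normal subgroup of $\Gamma$. It is transitive, so $\Gamma=KS$ and $y$ does not centralize $K$. Put $R=K\cap S$ and $\delta=\delta_{\langle y\rangle}$. By Lemma~\ref{lem:delta}(3), we have to show that
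\[
\delta(K)-\delta(R)\ge c\log|\Omega| .
\]

\subsubsection{}
Suppose that $K$ is abelian. Then $R=1$, and $K$ is an irreducible $\F_\ell[S]$-module for a prime $\ell\ne p$. The subgroup $R_0=N\cap S$ is normal of index at most $s$ in $S$. By Clifford's theorem, each irreducible $R_0$-constituent of $K$ has dimension at least $(\dim K)/s$. The element $y$ acts nontrivially on some composition factor of $K$ under $R_0\langle y\rangle$. Applying Lemma~\ref{lem:linear} to this factor, we obtain $\delta(K)\ge(c_1/s)\log|\Omega|$.

\subsubsection{}
From now on let $K=T_1\times\dots\times T_m$, where the $T_i$ are copies of a nonabelian simple group $T$. Then $p\ge3$. Let $J$ be the set of indices $i$ such that $y$ does not centralize $T_i$. We claim that $|J|\ge m/(2s)$.

Let $O$ be an $N$-orbit of indices that meets $J$. It has at least $m/s$ elements. If $y$ does not preserve $O$, it moves every element of $O$. If $y$ permutes $O$ nontrivially, it moves at least half of $O$, by Lemma~\ref{lem:delta}(3). Suppose that $y$ fixes each element of $O$, and that it centralizes $T_i$ for some $i\in O$. For $a\in N$, the conjugate $y^a$ centralizes $T_i^a$. So $y$ acts on $T_i^a$ as the element $(y^a)^{-1}y$ of $N$, whose order is prime to $p$. Thus $y$ centralizes $T_i^a$ for all $a\in N$, contrary to the choice of $O$. Hence $O\subset J$ in this last case, and the claim follows.

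Note that $\delta(A^p)=(p-1)\log|A|$ when $y$ permutes $p$ copies of a group $A$ cyclically. Let $R_i$ be the projection of $R$ to $T_i$. Since $S$ is transitive on the factors, either all the $R_i$ are proper, or $R_i=T_i$ for all $i$.

\subsubsection{}
Suppose that the $R_i$ are proper. The maximal subgroup $S$ normalizes $\prod R_i$, so $R=\prod R_i$. Put $e=|T_i:R_i|$, so that $|\Omega|=e^m$. An orbit of $p$ factors contributes $(p-1)\log e$ to $\delta(K)-\delta(R)$. A $y$-stable factor with index in $J$ contributes at least $c_0\log e$, by Lemma~\ref{lem:simple}(1). Hence
\[
\delta(K)-\delta(R)\ge c_0|J|\log e\ge\frac{c_0}{2s}\log|\Omega| .
\]

\subsubsection{}
Suppose that $R_i=T_i$ for all $i$. By Scott's lemma \cite[p.~328]{Sc}, the factors are partitioned into blocks, and $R$ is the product of one full diagonal subgroup for each block. The blocks have a common size $j$, and $j\ge2$ since $R\ne K$. We claim that $\delta(R)\le\delta(K)/2$.

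An orbit of $p$ blocks contributes $(p-1)\log|T|$ to $\delta(R)$, and $j$ times as much to $\delta(K)$. Now take a $y$-stable block, with diagonal subgroup $D$. Each $y$-stable factor in it is equivariantly isomorphic to $D$, so it contributes $\delta(D)$ to $\delta(K)$. Each orbit of $p$ factors in it contributes $(p-1)\log|T|\ge2\delta(D)$. The block contains such an orbit or two stable factors. This proves the claim.

By Lemma~\ref{lem:simple}(1) applied to the trivial subgroup, $\delta(K)\ge c_0|J|\log|T|$. Hence
\[
\delta(K)-\delta(R)\ge\frac{c_0}{4s}\log|K|\ge\frac{c_0}{4s}\log|\Omega| .
\]
This completes the proof of Theorem~\ref{thm:fpr}. \qed

\section{Lifting epimorphisms}\label{sec:lifting}
In this section we prove the main theorem in the following sharper form.

\begin{thm}\label{thm:lifting}
Let $G$ be a countably based profinite group satisfying Condition (2) of Theorem~\ref{thm:main}. Let $H\subset G$ be an open normal subgroup. Then every epimorphism $\Pi\to G/p(H)$ lifts to an epimorphism $\Pi\to G$.
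\end{thm}

We use two more known results.
\begin{itemize}
\item[(F5)] Let $G_1\to G_0$ be an epimorphism of finite groups with quasi-$p$ kernel. Then every epimorphism $\Pi\to G_0$ lifts to an epimorphism $\Pi\to G_1$ \cite[Theorem B]{Po1}.
\item[(F6)] Let $\Gamma$ be a finitely generated profinite group. Suppose that some finite group is not a quotient of any open subgroup of $\Gamma$. Then there is a constant $b$ such that $\Gamma$ has at most $j^b$ open maximal subgroups of index $j$, for every $j$ \cite{BPS,MS}.
\end{itemize}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Let $\Gamma$ be a finitely generated profinite group, and let $N\subset H$ be open normal subgroups. Suppose that $N$ is a pro-$p'$ group, and that $Q=H/N$ is a minimal normal subgroup of $\Gamma/N$ of order divisible by $p$. Then every epimorphism $\psi\colon\Pi\to\Gamma/p(H)$ lifts to an epimorphism $\Pi\to\Gamma$.
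\end{prop}

The proof occupies Sections~\ref{sec:step1}--\ref{sec:step4}.

\subsubsection{}\label{sec:step1}
Put $A=p(H)$ and $N_0=N\cap A$. The group $Q$ is quasi-$p$, so $AN=H$. Let $\bar\psi\colon\Pi\to\Gamma/H$ be the epimorphism induced by $\psi$.

Put $s=|\Gamma:N|$, and let $c=c(p,s)$ be as in Theorem~\ref{thm:fpr}. No $p$-group of order greater than $s$ is a quotient of an open subgroup of $\Gamma$. So (F6) applies to $\Gamma$ and gives a constant $b$. We choose $B>0$ so large that
\begin{equation}\label{eq:B}
cB\ge b+2\qquad\text{and}\qquad\bar\psi(I_x^B)=1\quad\text{for all }x\in\Sigma .
\end{equation}

\subsubsection{}
We first choose the finite cover, and force it to be deeply ramified.

\begin{lem}\label{lem:theta}
There are an epimorphism $\theta\colon\Pi\to\Gamma/N$ lifting $\bar\psi$ and a point $x_0\in\Sigma$ such that $\theta(I_{x_0}^B)$ is a nontrivial subgroup of $Q$.
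\end{lem}
\begin{proof}
Take a prime $\ell$ not dividing $s$, and an irreducible $\F_\ell[\Gamma/N]$-module $M$ on which $Q$ acts nontrivially. Then $[M,Q]=M$, so $M^m\rtimes Q$ is quasi-$p$ for every $m$. Take $m>(r+nB)\dim M$. By (F5), $\bar\psi$ lifts to an epimorphism $\Pi\to M^m\rtimes\Gamma/N$. Let $\theta$ be its projection to $\Gamma/N$. By Corollary~\ref{cor:conductor}, $\theta(I_{x_0}^B)\ne1$ for some $x_0$. This group lies in $Q$ by \eqref{eq:B}.
\end{proof}

The group $\Gamma/N_0$ is the fiber product of $\Gamma/N$ and $\Gamma/A$ over $\Gamma/H$. So $\theta$ and $\psi$ define a homomorphism $\bar\rho\colon\Pi\to\Gamma/N_0$. We claim that it is surjective. The group $\Pi_1=\ker\bar\psi$ maps onto each factor of $H/N_0=Q\times H/A$. As $Q$ is quasi-$p$ and $H/A$ is pro-$p'$, the image of $p(\Pi_1)$ is $Q\times1$. Hence $\Pi_1$ maps onto $H/N_0$, and the claim follows. It remains to lift $\bar\rho$ to an epimorphism onto $\Gamma$.

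\subsubsection{}
Let $L\subset N$ be an open normal subgroup of $\Gamma$. Put $\Gamma_L=\Gamma/L$ and $K=N_0L/L$. Then $\bar\rho$ induces an epimorphism $\Pi\to\Gamma_L/K$. Let $\mathcal H_L$ be the set of its lifts $\Pi\to\Gamma_L$. It is nonempty by (F1). Given one lift, the others correspond to the elements of $Z^1(\Pi,K)$, so $\mathcal H_L$ is finite.

\begin{lem}\label{lem:proportion}
Let $S\subset\Gamma_L$ be a maximal subgroup with $SK=\Gamma_L$. Then the proportion of the elements of $\mathcal H_L$ with image in $S$ is at most $|\Gamma_L:S|^{-b-2}$.
\end{lem}
\begin{proof}
By (F1) there is $\rho\in\mathcal H_L$ with image in $S$. Let $\Pi$ act on $K$ by conjugation through $\rho$. Then $\mathcal H_L$ is identified with $Z^1(\Pi,K)$, and the lifts with image in $S$ are identified with $Z^1(\Pi,K\cap S)$. Put $\Omega=\Gamma_L/S=K/(K\cap S)$. By Theorem~\ref{thm:GOS} and Lemma~\ref{lem:delta}(3), the proportion in question equals
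\begin{equation}\label{eq:proportion}
|\Omega|^{-r}\exp\Bigl(\,\sum_{x\in\Sigma}\int_0^\infty\log\fpr\bigl(\rho(I_x^u),\Omega\bigr)\,du\Bigr).
\end{equation}
All the integrands are nonpositive. Hence \eqref{eq:proportion} is at most $\fpr(\rho(I_{x_0}^B),\Omega)^B$.

By Lemma~\ref{lem:theta}, the $p$-group $\rho(I_{x_0}^B)$ lies in $H/L$ and contains an element $y$ of order $p$. Let $D$ be the normal closure of $y$ in $\Gamma_L$. Since $Q$ is a minimal normal subgroup and $y\notin N/L$, we have $D\cdot(N/L)=H/L$. So $D$ has index prime to $p$ in $H/L$. Therefore $D$ contains $p(H/L)=AL/L$, and hence $K$. As $K$ is transitive on $\Omega$, it follows that $y$ acts nontrivially on $\Omega$.

The group induced by $\Gamma_L$ on $\Omega$ is primitive. The image of $N/L$ in it is a nontrivial normal subgroup of order prime to $p$ and of index at most $s$. Theorem~\ref{thm:fpr} gives $\fpr(y,\Omega)\le|\Omega|^{-c}$. The lemma now follows from \eqref{eq:B}.
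\end{proof}

\subsubsection{}\label{sec:step4}
If an element of $\mathcal H_L$ is not surjective, its image lies in a maximal subgroup $S$, and $SK=\Gamma_L$. By Lemma~\ref{lem:proportion} and (F6), the proportion of such elements is at most
\[
\sum_{j\ge2}j^{b}\cdot j^{-b-2}<1 .
\]
Hence $\mathcal H_L$ contains an epimorphism. As $L$ varies, the epimorphisms in $\mathcal H_L$ form an inverse system of nonempty finite sets. An element of its limit is an epimorphism $\Pi\to\Gamma$ lifting $\bar\rho$, and hence $\psi$. This proves Proposition~\ref{prop:step}. \qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Since $G$ is countably based, there is a finite or infinite chain $H=H_0\supset H_1\supset\cdots$ of open normal subgroups, with trivial intersection, such that $H_i/H_{i+1}$ is a minimal normal subgroup of $G/H_{i+1}$ for each $i$. We have $G=\varprojlim_iG/p(H_i)$. So it suffices to show that every epimorphism $\Pi\to G/p(H_i)$ lifts to an epimorphism onto $\Gamma=G/p(H_{i+1})$.

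If $H_i/H_{i+1}$ has order prime to $p$, then $p(H_i)=p(H_{i+1})$ and there is nothing to prove. Suppose that its order is divisible by $p$. The open normal subgroup $N=H_{i+1}^{(p')}$ of $\Gamma$ is finitely generated by Condition (2), and so $\Gamma$ is finitely generated. We have $p(H_i/p(H_{i+1}))=p(H_i)/p(H_{i+1})$. Thus Proposition~\ref{prop:step}, applied to the subgroups $N\subset H_i/p(H_{i+1})$ of $\Gamma$, gives the lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every open subgroup of $\Pi$ is the fundamental group of an affine curve. So both conditions are necessary, by (F2). Conversely, Condition (1) and (F2) give an epimorphism $\Pi\to G/p(G)$. It lifts to an epimorphism onto $G$ by Theorem~\ref{thm:lifting} with $H=G$.
\end{proof}

\section{Applications of the lifting theorem}\label{sec:applications}
We apply Theorem~\ref{thm:main} to finitely generated groups, to other curves, and to varieties of higher dimension.

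\subsection{Finitely generated groups}

\begin{cor}
A finitely generated profinite group $G$ is a quotient of $\pi_1(U)$ if and only if $G^{(p')}$ is generated by $2g+n-1$ elements. In particular, the \'etale fundamental group of a complex curve of genus $g$ with $n$ punctures is a retract of $\pi_1(U)$.
\end{cor}
\begin{proof}
A finitely generated profinite group is countably based, and its open subgroups are finitely generated. This gives the first assertion. The fundamental group of the complex curve is free profinite of rank $2g+n-1$, so any epimorphism onto it splits.
\end{proof}

\subsection{Homomorphisms between fundamental groups of curves}

\begin{cor}\label{cor:curves}
Let $V$ be a smooth connected affine curve over a countable algebraically closed field of characteristic $p$. The following conditions are equivalent.
\begin{enumerate}
\item We have $r(U)\ge r(V)$.
\item There is an epimorphism $\pi_1(U)\to\pi_1(V)$.
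\item The group $\pi_1(V)$ is a retract of $\pi_1(U)$.
\end{enumerate}
\end{cor}
\begin{proof}
The group $\pi_1(V)$ is countably based. By (F2) it satisfies Condition (2) of Theorem~\ref{thm:main}, and it satisfies Condition (1) exactly when $r(V)\le r(U)$. Any epimorphism onto it splits, by (F1).
\end{proof}

For example, let $k=\Fbar_p$, let $U=\mathbb P^1\setminus\{0,1,\infty\}$, and let $V$ be an elliptic curve with one point removed. Each of $\pi_1(U)$ and $\pi_1(V)$ is a retract of the other. They are not isomorphic, since the fundamental group determines the genus \cite{Ta1}. There is no nonconstant morphism from $U$ to $V$ or to any Frobenius twist of $V$. So epimorphisms between the compact open subgroups considered in \cite{KY} need not come from geometry, and Tamagawa's conjecture does not extend from isomorphisms to epimorphisms.

\subsection{Varieties of higher dimension}

\begin{cor}
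Let $Y$ be a normal connected variety over a countable algebraically closed field of characteristic $p$. Then $\pi_1(Y)$ is a quotient of $\pi_1(U)$ if and only if $\pi_1(Y)^{(p')}$ is generated by $r(U)$ elements. In particular, over such a field, $\pi_1(\A^1)$ surjects onto $\pi_1(\A^m)$ for every $m$.
\end{cor}
\begin{proof}
The group $\pi_1(Y)$ is countably based, and its open subgroups are fundamental groups of normal connected varieties. So it suffices to see that $\pi_1(Y)^{(p')}$ is finitely generated for every such $Y$, which is well known. Indeed, by de Jong's theorem \cite{dJ} there is a dominant morphism $Y'\to Y$, where $Y'$ is the complement of a strict normal crossings divisor in a smooth connected projective variety. The image of $\pi_1(Y')$ in $\pi_1(Y)$ is open, and the tame quotient of $\pi_1(Y')$ is finitely generated by the Lefschetz theorem of \cite{EK}. The last assertion follows since $\pi_1(\A^m)^{(p')}$ is trivial.
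\end{proof}

For $m\ge2$, no morphism from a curve to $\A^m$ induces such an epimorphism. To see this, take a nonzero polynomial $f$ of degree prime to $p$ that vanishes on the image of the curve. The cover $z^p-z=f$ of $\A^m$ is connected, and it splits over the curve.

\section{Remark: Groups that are not countably based}\label{sec:uncountable}
If $k$ is uncountable, one might expect Theorem~\ref{thm:main} to hold for all groups with at most $|k|$ open subgroups. We show that it does not.

\begin{prop}\label{prop:uncountable}
There is a quasi-$p$ profinite group $G$ with $\aleph_1$ open subgroups such that $H^{(p')}$ is finite for every open subgroup $H$, and such that $G$ is not a quotient of $\pi_1(U)$ for any $k$ and $U$.
\end{prop}
\begin{proof}
Let $\omega_1$ be the first uncountable ordinal. Put $C=\prod_{\mu<\omega_1}C_\mu$, where $C_\mu=\Z/p$. Take a prime $\ell\equiv1\bmod p$ and a faithful character $\chi\colon\Z/p\to\F_\ell^\times$. For $\mu<\nu<\omega_1$, let $M_{\mu\nu}$ be $\F_\ell$, with $(a_\lambda)\in C$ acting by $\chi(a_\mu+a_\nu)$. Choose positive integers $f(\mu,\nu)$ such that $\mu\mapsto f(\mu,\nu)$ is injective for each $\nu$. This is possible since each $\nu$ is countable. Put
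\[
G=\Bigl(\,\prod_{\mu<\nu}M_{\mu\nu}^{f(\mu,\nu)}\Bigr)\rtimes C .
\]
This group is quasi-$p$. An open normal subgroup $H$ contains $C_\mu$ for all $\mu$ outside a finite set $F$. The normal subgroup $p(H)$ then contains $M_{\mu\nu}^{f(\mu,\nu)}$ unless both $\mu$ and $\nu$ lie in $F$. So $p(H)$ is open. It follows that $H^{(p')}$ is finite for every open subgroup $H$.

Suppose that there is an epimorphism $\Pi\to G$. For each $\mu$, choose a positive integer $B_\mu$ such that $I_x^{B_\mu}$ has trivial image in $C_\mu$ for all $x\in\Sigma$. Corollary~\ref{cor:conductor} gives
\[
f(\mu,\nu)\le r+n\max(B_\mu,B_\nu).
\]
There is an uncountable set of indices on which $B_\mu$ is constant. Some $\nu$ in this set has infinitely many predecessors in it. Then $f(\mu,\nu)$ is bounded on infinitely many $\mu$, which contradicts injectivity.
\end{proof}

\end{document}
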